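# All but finitely many one-cusped hyperbolic 3-manifolds have at most six exceptional Dehn fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that only finitely many one-cusped hyperbolic 3-manifolds have more than six exceptional Dehn fillings. We also classify, up to finitely many manifolds, all pairs of exceptional slopes at distance at least four. Both results follow from explicit bounds: exceptional slopes have distance at most 4 if the volume is at least 20, and at most 3 if the volume is at least 1000.

## 1. Introduction

Throughout, $M$ is an orientable complete hyperbolic 3-manifold of finite volume $V$ with one cusp. A slope $r$ is *exceptional* if the Dehn filling $M(r)$ is not hyperbolic. Let $e(M)$ be the number of exceptional slopes, and $\Delta(r,r')$ the intersection number, or distance, of two slopes.

### Previous results

Agol [Ag2] proved that, outside a finite set of manifolds, exceptional slopes satisfy $\Delta\le5$, and hence $e(M)\le8$. Lackenby and Meyerhoff [LM] proved that $\Delta\le 8$ and $e(M)\le10$ always hold. Gabai, Haraway, Meyerhoff, N. Thurston and Yarmola [GHMTY] proved that $e(M)\le8$ unless $M$ is the figure-eight knot complement.

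Infinitely many manifolds have $e(M)=6$ [MP], but only eleven are known with $e(M)\ge7$ [Go, Du]. It has been conjectured that there are only finitely many with $e(M)\geq 7$ ([Ki, Problem 1.77]; see [Ag2, §1]). Agol also asked for the classification of exceptional pairs with $\Delta>4$. He suspected that they all come from the Whitehead link and the $(-2,3,8)$-pretzel link, and noted that the question seemed out of reach of his method.

Gordon and Wu [GW] classified the pairs with $\Delta=4$ or $5$ for which both fillings are toroidal. The obstacle in general has been small Seifert fibred fillings; see [BGZ] for partial results. For manifolds with more cusps the following is known.

**Theorem (Gordon–Wu [GW, Corollary 1.4]).** *There are four two-cusped hyperbolic manifolds $W_1,\dots,W_4$, each with a distinguished pair of slopes on one cusp, with the following property. If a hyperbolic manifold $N$ with at least two cusps has exceptional slopes $r,r'$ on one cusp with $\Delta(r,r')\ge4$, then $(N,\{r,r'\})$ is homeomorphic to some $W_i$ with its distinguished pair. The distance is $5$ for $W_3$ and $4$ for the others.*

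Here $W_1,W_2,W_3$ are the complements of the Whitehead link, the two-bridge link $3/10$ and the $(-2,3,8)$-pretzel link. The manifold $W_4$ is called $M_{14}$ in [GW].

### New results

**Theorem A.** *All but finitely many $M$ have $e(M)\le 6$.*

**Theorem B.** *For all but finitely many $M$, every pair of exceptional slopes with $\Delta\ge4$ arises from the distinguished pair of some $W_i$ by filling the other cusp. In particular, all but finitely many $M$ having exceptional slopes with $\Delta>4$ are fillings of the $(-2,3,8)$-pretzel link complement.*

The number six in Theorem A is optimal. Both theorems follow from the next one.

**Theorem C.** *Let $r,r'$ be exceptional slopes of $M$.*

1. *If $V\ge20$, then $\Delta(r,r')\le4$, and $e(M)\le6$.*
2. *If $V\ge1000$, then $\Delta(r,r')\le3$.*

Let $A$ be the area of the maximal cusp torus. The main geometric theorem of [Ag2] says that $A<2\pi-\varepsilon$ bounds $V$ in terms of $\varepsilon$. Its proof uses the density theorem for Kleinian groups and gives no explicit bound. Along the way we obtain a short proof with a logarithmic bound.

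**Theorem D.** *If $A<2\pi$, then $V\le\pi+\pi\log\dfrac{\pi}{2\pi-A}$. In particular, if $M$ has exceptional slopes with $\Delta\ge6$, then $V<10.71$.*

We do not identify the finite sets of exceptions in Theorems A and B. Thus it remains open whether the eleven known manifolds are the only ones with $e(M)\ge7$.

### Method

Let $\ell(r)$ be the length of $r$ on the maximal cusp torus. Then
$$\Delta(r,r')\,A\le\ell(r)\,\ell(r'). \tag{1}$$
By the 6-theorem [Ag1, La] and geometrization, exceptional slopes have $\ell(r)\le6$.

We define a number $\Phi\in[25/4,9]$ from the second and third shortest geodesic arcs joining the cusp to itself. We then show that, up to errors that tend to zero as $V\to\infty$,
$$\ell(r)^2\le4\Phi\quad\text{for exceptional } r,\qquad A\ge\Phi+\left(2\pi-\tfrac{25}4\right).$$
Since $2\pi>25/4$, inequality (1) gives $\Delta<4$.

The length estimate (§4) comes from counting edges in a Delaunay triangulation of a singular surface. The area estimate (§§5–6) comes from expanding the cusp past its self-tangencies and applying Gauss–Bonnet to its boundary.

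Several ideas are borrowed. Singular punctured surfaces are used as in [Ag1, La]. The spectrum of arc lengths is used in [CM, GMM]. Lackenby and Meyerhoff [LM] improved the 6-theorem in terms of the second arc, using horizontal slices of the Ford domain. Our use of the genus of the expanded cusp boundary is in the spirit of [GMM]. Proposition 3.1 is Agol's relator bound [Ag2, §5], extended to arbitrary arcs.

## 2. Notation

Write $M=\mathbb H^3/G$, and let $\mathcal P$ be the set of parabolic fixed points. The maximal cusp lifts to horoballs $B_p$, $p\in\mathcal P$. Let $b_p$ be the signed distance from $\partial B_p$, negative inside $B_p$. For $p\ne q$ put
$$t(p,q)=e^{-d(B_p,B_q)}\le1 .$$
Use the upper half-space model, with $B_\infty$ the set of points of height at least $1$. Let $P\cong\mathbb Z^2$ be the stabilizer of $\infty$, so that $T=\mathbb C/P$ has area $A$. The Euclidean diameter of $B_q$ is $t_q=t(\infty,q)$, and
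$$|q-q'|^2=\frac{t_q\,t_{q'}}{t(q,q')}. \tag{2}$$

An *edge* is an unordered pair of distinct points of $\mathcal P$. List the $G$-orbits of edges as $\mathcal E_1,\mathcal E_2,\dots$, so that their $t$-values satisfy $1=t_1\ge t_2\ge\cdots\to0$. Let $\Gamma_k$ be the graph with vertex set $\mathcal P$ and edge set $\mathcal E_k$.

The group $G$ is torsion-free, and no nontrivial element fixes two points of $\mathcal P$. So $G$ acts freely on edges and on unordered triples. Hence each orbit of edges contains exactly two $P$-orbits of edges through $\infty$, and each orbit of triples contains exactly three $P$-orbits of triples through $\infty$.

Define
$$s_i=\max(t_i,\tfrac12),\qquad \phi(t,s)=\frac{(ts+t+s)^2}{ts},\qquad \Phi=\phi(s_2,s_3).$$
For $\frac12\le s\le t\le1$ we have
$$0\le\frac{\partial\phi}{\partial s}=t+2+\frac1t-\frac t{s^2}\le3. \tag{3}$$
Since $\phi(t,\frac12)=\frac92t+3+\frac1{2t}$ and $\phi(t,t)=(2+t)^2$, it follows that $25/4\le\Phi\le9$.

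Call a connected subset of $M$ *elementary* if its fundamental group has abelian image in $G$.

**Lemma 2.1.**

(a) *Every embedded sphere or torus in $M$ separates. One of its sides is a ball, a solid torus, a cusp neighbourhood, or a knot exterior contained in a ball. That side is elementary.*

(b) *Let $Y\subset M$ be a connected nonelementary submanifold of codimension zero, and let $W$ be a component of $\overline{M\setminus Y}$. If some component of $\partial W$ is a sphere or torus, then $W$ is elementary.*

(c) *A relatively compact elementary domain $W$ with piecewise smooth boundary satisfies $\operatorname{vol}W\le\frac12\operatorname{area}\partial W$. Here a face that $W$ meets from both sides is counted twice.*

*Proof.* Part (a) is standard, as $M$ is irreducible and atoroidal. In (b), the sphere or torus separates $Y$ from $W$, and its elementary side cannot contain $Y$. In (c), the image of $\pi_1W$ fixes a point at infinity. The gradient of a Busemann function at that point descends to a unit vector field on $W$ with divergence $2$. Apply the divergence theorem. ∎

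## 3. Short cycles bound the volume

**Proposition 3.1.** *If some $\Gamma_k$ contains an embedded cycle of length $m\ge3$, then $V\le\pi(m-2)$.*

*Proof.* Let the cycle be $p_0,\dots,p_{m-1}$. Span it by the $m-2$ ideal triangles $p_0p_ip_{i+1}$. Let $Y_0\subset M$ be the union of their projections with a small horocusp $C$. It suffices to show that every component of $M\setminus Y_0$ is elementary. Indeed, Lemma 2.1(c) then gives
$$V-\operatorname{vol}C\le\pi(m-2)+\tfrac12\operatorname{area}\partial C,$$
and we let $C$ shrink.

Let $Y$ be a regular neighbourhood of $Y_0$. It contains $C$ and the geodesic representing $\mathcal E_k$, so it is nonelementary. Suppose that a component $W$ of $\overline{M\setminus Y}$ is nonelementary. By Lemma 2.1(b), the components of $\partial W$ have genus at least two. Let $X$ be the connected manifold $\overline{M\setminus W}$, with its cusp truncated, so that $\partial X=T\sqcup\partial W$.

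The cusp and the geodesic define a homomorphism
$$\psi:P*\mathbb Z\to\pi_1X$$
with nonabelian image $H$. Our cycle gives a word with $m$ occurrences of the generator of $\mathbb Z$ or its inverse. The word is cyclically reduced because $p_{i-1}\ne p_{i+1}$, and it is null-homotopic in $Y_0$. So $\psi$ is not injective. We derive a contradiction.

*The structure of $X$.* The elementary side of a sphere or torus in $X$ cannot contain $W$. Therefore $X$ is irreducible, and each essential torus in $X$ bounds a knot exterior in $X$. Cut $X$ along a maximal family of disjoint, nonparallel essential tori. The piece $X_0$ containing $T$ then also contains $\partial W$. By Thurston's hyperbolization theorem, its interior has a complete hyperbolic metric, necessarily of infinite volume.

Let $\pi_1X$ act on the Bass–Serre tree of this decomposition, and let $v_0$ be the vertex with stabilizer $\pi_1X_0$. The boundary tori of $X_0$ correspond to distinct cusps, so each nontrivial element of $P$ fixes only $v_0$. Since $P$ is malnormal in $\pi_1X_0$, it is malnormal in $\pi_1X$.

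By the relative core theorem [Mc], the cover of $X$ with group $H$ has a compact irreducible core $K$ having the lift of $T$ as a boundary component. The manifold $K$ is aspherical.

*Case 1: $\partial K$ has a component of genus at least two.* The total genus of $\partial K$ is at most $b_1(K)$, and $b_1(K)\le3$ because $H$ has three generators. So $b_1(K)=3$, and $\partial K$ consists of $T$ and a genus two surface. Hence $\chi(K)=-1$ and $b_2(K)=1$. As $\partial K$ is disconnected, $[T]$ is nonzero and spans $H_2(K;\mathbb Q)$.

Thus $P*\mathbb Z\to H$ is an isomorphism on $H_1(\,\cdot\,;\mathbb Q)$ and is onto on $H_2(\,\cdot\,;\mathbb Q)$. By Stallings' theorem [St], its kernel lies in every term of the rational lower central series. But $\mathbb Z^2*\mathbb Z$ is residually torsion-free nilpotent [Ma]. So $\psi$ is injective, a contradiction.

*Case 2: $\partial K$ consists of tori.* Let $K_0$ be the JSJ piece of $K$ containing $T$. Since $H$ is nonabelian, $\pi_1K_0$ strictly contains $P$. If $K_0$ were Seifert fibred, the fibre would generate a normal subgroup lying in $P$, contrary to malnormality. So $K_0$ is hyperbolic of finite volume.

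Its group does not split over an abelian subgroup, so it fixes a vertex of the tree. That vertex is $v_0$, since $P\subset\pi_1K_0$. Thus $\pi_1K_0\subset\pi_1X_0$ is a finitely generated, nonelementary, torsion-free Kleinian group of infinite covolume. Such a group has negative Euler characteristic, whereas $\chi(K_0)=0$. This is again a contradiction. ∎

## 4. The length of an exceptional slope

**Proposition 4.1.** *Every exceptional slope $r$ satisfies $\ell(r)\le2\sqrt\Phi+10/V$.*

Let $\overline M$ be the compact manifold with interior $M$. We first construct a singular surface, treating all types of exceptional filling at once.

**Lemma 4.2.** *If $r$ is exceptional, there are a compact connected oriented surface $F$ with $\chi(F)<0$ and a map $h:(F,\partial F)\to(\overline M,\partial\overline M)$ with the following properties.*

- *Every boundary circle is essential in $\partial\overline M$, and at least $-\chi(F)$ of them represent multiples of $r$.*
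- *No essential simple arc of $F$ has image homotopic, rel endpoints, into $\partial\overline M$.*

*Proof.* Write $Y=M(r)=\overline M\cup J$, where $J$ is the solid torus. For a covering $Y'\to Y$, let $M'$ and $J'$ be the preimages of $\overline M$ and $J$. Consider maps $h:(F,\partial F)\to(M',\partial M')$ of compact connected oriented surfaces.

Call a boundary circle *meridional* if it is null-homotopic in $J'$. Put $w(F)=2\operatorname{genus}(F)+k$, where $k$ is the number of non-meridional circles. Call $h$ *admissible* if $w(F)\le2$ and
$$h_*[F]\ne0\quad\text{in } H_2(M',\partial M')=H_2(Y',J').$$
If $w(F)=1$, then $h$ is automatically admissible, because its boundary is nonzero in $H_1(J')$.

An admissible map exists for some $Y'$. Indeed, by geometrization one of the following holds.

- $\pi_1Y$ is finite. Take $Y'=Y$ and a singular disc bounded by a nonzero power of the core of $J$, pushed to $\partial J$.
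- $\pi_2Y\ne0$. Take a homologically nontrivial sphere in the universal cover.
- $Y$ is aspherical and $\mathbb Z^2\subset\pi_1Y$. Take a singular torus generating $H_2$ of the corresponding cover.

In each case, make the surface transverse to the cores of $J'$ and remove the resulting meridian discs. In the last two cases the relative class is nonzero because $H_2(J')=0$.

Choose an admissible map with $\chi(F)$ maximal. No boundary circle is null-homotopic in $\partial M'$, since we could cap it off. Since $M$ is hyperbolic, maps of spheres, discs, annuli and tori represent zero in $H_2(M',\partial M')$. Hence $\chi(F)<0$. If there are $n$ meridional circles, then $-\chi(F)=n+w(F)-2\le n$.

Suppose an essential simple arc can be homotoped into $\partial M'$. Cutting along it preserves the homology class and raises $\chi$ by one. If the arc joins different boundary circles, $w$ does not increase. The same is true if it joins a circle to itself and is nonseparating, since the genus drops by one and $k$ increases by at most two. Both cases contradict maximality.

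So the arc separates $F$ into pieces $F_1,F_2$. Neither is a disc, so both have larger Euler characteristic than $F$. Also $w(F_1)+w(F_2)\le4$. If both have $w\le2$, one of them is admissible. Otherwise we may assume $w(F_2)\ge3$ and $w(F_1)\le1$. If $w(F_1)=0$, the new boundary circle of $F_1$ is meridional, which forces $w(F_2)=w(F)\le2$. So $w(F_1)=1$, and $F_1$ is admissible. Again this contradicts maximality.

Projecting $h$ to $\overline M$ proves the lemma. ∎

*Proof of Proposition 4.1.*

**Step 1: straightening.** Take $F$ and $h$ from Lemma 4.2, and let $S$ be the interior of $F$. The map $h$ sends the punctures of the universal cover $\widetilde S$ equivariantly to $\mathcal P$. The two ends of a lift of an essential simple arc go to distinct points.

Choose an ideal triangulation of $S$ and straighten $h$ on each triangle. This gives $S$ a hyperbolic metric for which $h$ is 1-Lipschitz. On the triangles around a puncture $v$ of $\widetilde S$, the functions $b_{h(v)}\circ h$ fit together to a Busemann function $b_v$, invariant under the stabilizer of $v$. So the metric is complete, and the level sets $b_v=0$ define a horocycle at each puncture.

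Since $h$ is 1-Lipschitz, following a ray towards $v$ shows that $b_{h(v)}\circ h\le b_v$ on all of $\widetilde S$. Let $e$ be a simple geodesic arc between punctures, with a lift joining $v$ to $v'$. Its *$\lambda$-length* is $\lambda(e)=\exp(d/2)$, where $d$ is the constant value of $b_v+b_{v'}$ along the lift. Since $b_p+b_q\ge d(B_p,B_q)$ everywhere in $\mathbb H^3$, we get
$$\lambda(e)^{-1}\le\sqrt{t(e)},\qquad\text{where } t(e)=t(h(v),h(v')). \tag{4}$$

Let $L$ be the total length of the horocycles, and let $\tau=-2\chi(S)$ be the number of triangles in any ideal triangulation. At least $\tau/2$ horocycles represent nonzero multiples of $r$. Each of these has length at least $\ell(r)$, as one sees by comparing lengths deep in the cusp. Thus
$$\ell(r)\le 2L/\tau. \tag{5}$$

**Step 2: the Delaunay triangulation.** We use the following facts from Penner [Pe]. A complete finite-area hyperbolic surface with a horocycle at each puncture has a geodesic ideal triangulation with two properties.

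- The $\lambda$-lengths of each triangle are the side lengths of a nondegenerate Euclidean triangle.
- The two Euclidean angles $\alpha,\alpha'$ opposite any edge satisfy $\alpha+\alpha'\le\pi$.

Moreover, the three horocyclic arcs of a triangle with $\lambda$-lengths $\lambda_i$ and opposite Euclidean angles $\alpha_i$ have total length
$$\frac{\lambda_1^2+\lambda_2^2+\lambda_3^2}{\lambda_1\lambda_2\lambda_3}=\sum_{i=1}^3\frac{2\cos\alpha_i}{\lambda_i}. \tag{6}$$

Give $S$ this triangulation, keeping its metric and horocycles. For each edge put $\theta_e=(\pi-\alpha-\alpha')/2\in[0,\pi/2)$. Then $\sum_e\theta_e=\pi\tau/4$ and $\cos\alpha+\cos\alpha'\le2\sin\theta_e$. By (4) and (6),
$$L\le4\sum_e\sqrt{t(e)}\,\sin\theta_e. \tag{7}$$

**Step 3: each orbit accounts for at most about a third of the edges.** Let $N_k$ be the number of edges of $S$ that $h$ sends to $\mathcal E_k$, and put $\eta=2\pi/V$. We claim that
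$$2N_k\le(1+\eta)\tau. \tag{8}$$

Cut $S$ along these $N_k$ edges. Consider a component with $j$ triangles and $m$ boundary sides. Its dual graph is connected, with $j$ vertices and $(3j-m)/2$ edges. If this graph is not a tree, then $m\le j$.

If it is a tree, the component is an ideal polygon with $m=j+2$ sides. All its sides and diagonals are essential simple arcs of $S$. So the vertices of a lift of the polygon go to distinct points of $\mathcal P$, and form an embedded $m$-cycle in $\Gamma_k$. Proposition 3.1 gives $V\le\pi j$, and hence $m\le(1+\eta)j$. Summing over the components proves (8).

**Step 4: optimization.** The Euclidean triangle with sides $s_1^{-1/2},s_2^{-1/2},s_3^{-1/2}\in[1,\sqrt2]$ has no obtuse angle. Write its opposite angles as $\pi/2-\theta_i$. Then $\theta_1\ge\theta_2\ge\theta_3\ge0$ and $\sum\theta_i=\pi/2$. By the law of sines, $c=\sqrt{s_i}\cos\theta_i$ is independent of $i$. Concavity of the sine gives, for $0\le\theta\le\pi/2$,
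$$\sqrt{s_i}\sin\theta\le c\,\theta+d_i,\qquad d_i=\sqrt{s_i}\sin\theta_i-c\,\theta_i=c(\tan\theta_i-\theta_i).$$
Here $d_1\ge d_2\ge d_3\ge0$. By the identity (6),
$$c\pi+2(d_1+d_2+d_3)=2\sum_i\sqrt{s_i}\sin\theta_i=\sqrt\Phi .$$

There are $3\tau/2$ edges, and those not sent to $\mathcal E_1$ or $\mathcal E_2$ have $t(e)\le s_3$. So (7) and (8) give
$$L\le c\pi\tau+4\left[(d_1-d_3)N_1+(d_2-d_3)N_2+\tfrac32\tau d_3\right]\le\tau\left(\sqrt\Phi+4\eta d_1\right).$$

Put $a=1/s_2$ and $b=1/s_3$. Then $\sin\theta_1=(a+b-1)/(2\sqrt{ab})$. This expression is nondecreasing in each of $a,b\in[1,2]$, so it is at most $3/4$. Therefore
$$d_1=\sin\theta_1-\theta_1\cos\theta_1\le\tfrac34-\tfrac{\sqrt7}{4}\arcsin\tfrac34<0.19 .$$
By (5), $\ell(r)\le2\sqrt\Phi+16\pi(0.19)/V\le2\sqrt\Phi+10/V$. ∎

## 5. Gauss–Bonnet on the expanding cusp

Put $U_p=e^{-2b_p}$ and $U=\max_pU_p$. The function $U$ descends to $M$, where it has a positive minimum. The set $\{U\ge u\}\subset M$ is the maximal cusp when $u=1$, and it grows as $u$ decreases. For $u<1$ it is connected and nonelementary. Let $\Sigma(u)=\{U=u\}\subset M$.

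At the point $(z,y)$ of the upper half-space,
$$U_\infty=y^2,\qquad U_q=\left(\frac{t_q\,y}{|z-q|^2+y^2}\right)^2 .$$
So on the horosphere $U_\infty=u$, the set where $U_q\ge u$ is the disc
$$D_q(u)=\{z:|z-q|^2\le t_q-u\}.$$
Let $\Omega(u)\subset T$ be the complement of the images of the interiors of these discs, and let $f(u)$ be its Euclidean area. Thus $\Omega(u)$ is the slice of the Ford domain at height $\sqrt u$. The function $f$ is continuous and nondecreasing, with $f(u)=A$ for $u\ge1$. Moreover,
$$\operatorname{area}\Sigma(u)=\frac{f(u)}u,\qquad\operatorname{vol}\{U\ge u\}=\int_u^\infty\frac{f(v)}{2v^2}\,dv. \tag{9}$$

For $x\in\mathbb H^3$, let $I(x)=\{p:U_p(x)=U(x)\}$, and let $n_p$ be the unit vector at $x$ pointing towards $p$. Call $u\in(0,1)$ *regular* if two conditions hold.

- $u$ is none of the $t_k$.
- Whenever $U(x)=u$ and $|I(x)|\ge3$, the set $I(x)$ lies on the boundary of a hyperbolic plane not containing $x$.

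All but countably many $u$ are regular. Indeed, three of the functions $U_p$ agree at no more than one point of the plane spanned by their centres. Four whose centres are not on a circle agree at no more than one point of $\mathbb H^3$.

Let $u$ be regular and $U(x)=u$. The vectors $n_p$, $p\in I(x)$, lie in an open hemisphere. So there is a direction in which all these $U_p$ increase, and $\Sigma(u)$ is a closed surface. It is obtained from $\Omega(u)$ by gluing boundary arcs and circles in pairs.

The points with $|I(x)|\ge3$ are the *vertices* of $\Sigma(u)$. At a vertex, the $n_p$ lie on a small circle of the unit sphere, so they are the vertices of a convex spherical polygon. Let $\kappa(x)>0$ be its area.

Each arc of $\partial\Omega(u)$ subtends an angle at the centre of its circle. Let $\Theta(u)$ be the sum of these angles, a full circle counting $2\pi$. For a component $\Sigma'$ of $\Sigma(u)$, let $\Theta(\Sigma')\ge0$ be the contribution of the components of $\Omega(u)$ that form $\Sigma'$.

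**Lemma 5.1.** *For regular $u$,*
$$f'(u)=\tfrac12\Theta(u),\qquad\Theta(\Sigma')=-2\pi\chi(\Sigma')+\sum_{x\text{ vertex of }\Sigma'}\kappa(x).$$

*Proof.* A circle of radius $\rho=\sqrt{t_q-u}$ shrinks at speed $1/(2\rho)$. So an exposed arc of angle $\theta$ contributes $\theta/2$ to $f'$.

Give $\Sigma'$ the Euclidean metric of $\Omega(u)$. The boundary arcs of its faces have total geodesic curvature $-\Theta(\Sigma')$. At a corner $z$ between $\partial D_q$ and $\partial D_{q'}$, the interior angle of $\Omega(u)$ is $\pi-\angle qzq'$. The angle $\angle qzq'$ is the angle of the spherical polygon at $n_\infty$. By the area formula for spherical polygons, the angle defect of $\Sigma'$ at a vertex $x$ is therefore $\kappa(x)$. The second formula is now the Gauss–Bonnet theorem. ∎

Let $u_*\in(0,1]$ be the supremum of the regular $u$ for which $\Sigma(u)$ has no component of genus at least two. Such $u$ exist, because $\Sigma(u)$ is empty for small $u$. By Lemma 5.1,
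$$f'(u)\ge2\pi\quad\text{for all regular } u>u_*. \tag{10}$$

If $u$ is regular and $\Sigma(u)$ consists of spheres and tori, then Lemma 2.1(b),(c) gives $\operatorname{vol}\{U\le u\}\le f(u)/(2u)$. By (9) and continuity,
$$V\le\frac{f(u_*)}{2u_*}+\int_{u_*}^\infty\frac{f(v)}{2v^2}\,dv\le\frac A{u_*}. \tag{11}$$

**Proposition 5.2.** *If $u_*\le u\le1$ and $\delta=2\pi u-f(u)>0$, then*
$$V\le\frac{A+\delta}{2u}+\pi\log\frac{\pi u}\delta .$$

*Proof.* Since $f$ is monotone, (10) gives $f(v)\le2\pi v-\delta$ on $[u_*,u]$. Use this in (11), together with $f\le A$ on $[u,\infty)$, to get
$$V\le\frac{A+\delta}{2u}+\pi\log\frac u{u_*}+\pi-\frac\delta{u_*}.$$
As a function of $u_*>0$, the right side is largest at $u_*=\delta/\pi$. ∎

*Proof of Theorem D.* Take $u=1$ in Proposition 5.2. If two exceptional slopes have $\Delta\ge6$, then $A\le6$ by (1) and the 6-theorem. Finally, $\pi+\pi\log\frac{\pi}{2\pi-6}<10.71$. ∎

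## 6. A sharper area estimate

Inequality (10) discards the curvature at the vertices. We now use it in the range $u>\frac12$.

**Proposition 6.1.** *If $V>\max(2A,2\pi)$, then $u_*<\frac12$ and*
$$A\ge f(\tfrac12)+\pi+\Phi-\tfrac{25}4 .$$

Assume this hypothesis for the rest of the section. By (11), $u_*<\frac12$. By Proposition 3.1, $\Gamma_1$ has no cycle of length 3 or 4. If $t_2\le\frac12$, then $\Phi=25/4$ and the proposition follows from (10). So assume $t_2>\frac12$.

### 6.1. Geometry at levels above one half

Let $u>\frac12$ be regular. We record three facts.

**(i)** *No disc $D_q(u)$ contains the centre of another nonempty disc $D_{q'}(u)$.* Indeed, by (2),
$$|q-q'|^2\ge t_qt_{q'}>t_q/2>t_q-u .$$

**(ii)** *If $U_p(x)=U_q(x)=u$, then $\langle n_p,n_q\rangle=1-2u/t(p,q)<0$.* To see this, take $p=\infty$. Then $n_q$ is the reflection of the vertical unit vector in the hemisphere $|z-q|^2+y^2=t_q$. The unit normal of that hemisphere at $x$ has vertical component $\sqrt{u/t_q}$.

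Vectors in an open half-space with pairwise negative inner products are linearly independent. So every vertex of $\Sigma(u)$ is trivalent, and each component of $\Sigma(u)$ has an even number of vertices.

**(iii)** *Among spherical triangles with all sides in $[\pi/2,\pi)$, the area is nondecreasing in each side.* Indeed, the angle opposite the side $a$ has cosine
$$\frac{\cos a-\cos b\cos c}{\sin b\sin c}=-\frac{|\cos a|+|\cos b|\,|\cos c|}{\sin b\sin c},$$
which is nonincreasing in each of $a,b,c$.

For $u\ge\frac12$ and $0<t\le1$, define $k_t(u)$ as follows. If $u\ge t$, put $k_t(u)=0$. If $u<t$, let $k_t(u)$ be the area of the spherical triangle whose sides have cosines
$$1-2u,\qquad1-2u,\qquad1-2u/t,$$
provided these sides have sum less than $2\pi$. This condition is equivalent to $u<1-\frac1{4t}$. If it fails, put $k_t(u)=2\pi$. Always $k_t\le 2\pi$, and by (iii), $k_t$ is nondecreasing on $[\frac12,t)$.

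**Lemma 6.2.** *For regular $u>\frac12$, we have $f'(u)\ge2\pi+k_{t_2}(u)$.*

*Proof.* By (10) we may assume $u<t_2$. Let $\Sigma'$ be a component of $\Sigma(u)$ of genus at least two.

Suppose $\Sigma'$ has a vertex. Then it has at least two. At a vertex $x$, the three edges spanned by $I(x)$ are not all in $\mathcal E_1$, so one of them has $t$-value at most $t_2$. By (ii) and (iii), $\kappa(x)\ge k_{t_2}(u)$. Lemma 5.1 gives $\Theta(u)\ge4\pi+2k_{t_2}(u)$.

Suppose $\Sigma'$ has no vertex. Then some component of the preimage of $\Omega(u)$ in $\mathbb C$ is bounded by disjoint full circles. It is therefore the complement of the corresponding open discs. The centre of any further disc would have to lie in one of these, contrary to (i). So all the circles are fully exposed. Since $u<t_2$, there are at least four $P$-orbits of circles. Hence $\Theta(u)\ge8\pi\ge4\pi+2k_{t_2}(u)$. ∎

Put $u_1=\max\left(\frac12,\;t_2-\frac14t_2^2\right)$.

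**Lemma 6.3.** *For regular $u>u_1$, we have $f'(u)\ge2\pi+\sum_{j\ge2}k_{t_j}(u)$.*

*Proof.* Call a triple in $\mathcal P$ *active* if its three horoballs $\{U_p\ge u\}$ have a common point.

The three horospheres of an active triple also have a common point. To see this, take a boundary point of the intersection of the horoballs, and move to $\infty$ the centre of a horosphere containing it. The other two horoballs give intersecting discs, and by (i) their circles meet.

*Every active triple has exactly two edges in $\mathcal E_1$.* It cannot have three. Suppose it has at most one. By (ii), the angles between the three vectors $n_p$ at a common point of the horospheres are at least $\alpha,\beta,\beta$, where
$$\sin^2(\alpha/2)=u,\qquad\sin^2(\beta/2)=u/t_2 .$$
The angles between three unit vectors sum to at most $2\pi$, so $\alpha/2\le\pi-\beta\le\pi/2$. Hence
$$u\le\sin^2\beta=4\,\frac u{t_2}\left(1-\frac u{t_2}\right).$$
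This says $u\le t_2-\frac14t_2^2$, a contradiction.

Since $\Gamma_1$ has no 4-cycle, two consequences follow.

- An edge outside $\mathcal E_1$ lies in at most one active triple. So each $\mathcal E_j$ with $j\ge2$ occurs in at most one orbit of active triples.
- No four of the horoballs have a common point. Otherwise, among the six edges joining their centres, those outside $\mathcal E_1$ would form a perfect matching, and the other four would form a 4-cycle. Thus no three discs $D_q(u)$ have a common point.

We can now compute $\Theta(u)$ by inclusion–exclusion. If two circles centred at $q,q'$ cross at $z$, the two arcs bounding their lens subtend a total angle $2(\pi-\angle qzq')$. An orbit of active triples gives three lenses modulo $P$, one for each angle of its spherical triangle. If that triangle has area $\kappa$, these lenses remove a total angle
$$2\bigl(3\pi-(\pi+\kappa)\bigr)=2(2\pi-\kappa). \tag{12}$$
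If the third edge of the triple is in $\mathcal E_j$, then $\kappa=k_{t_j}(u)$.

Each $j$ with $t_j>u$ supplies two circles modulo $P$, of total angle $4\pi$. Therefore
$$\tfrac12\Theta(u)\ge2\pi\,\#\{j:t_j>u\}-\sum_{j\ge2,\ t_j>u}\bigl(2\pi-k_{t_j}(u)\bigr)=2\pi+\sum_{j\ge2}k_{t_j}(u).\qquad ∎$$

### 6.2. Two calculations

For $\frac12<t\le1$, put $E(t)=\int_{1/2}^tk_t(u)\,du$ and $x=\sqrt{2t-1}\in(0,1]$.

**Lemma 6.4.** *We have $E(t)\ge\frac\pi2x^2+\frac23x^3$. In particular, $E(t)\ge\pi(t-\frac12)$.*

*Proof.* Take any three horoballs in $\mathbb H^3$ with pairwise $t$-values $1,1,t$. Placing each centre at $\infty$ in turn gives three pairs of discs at level $u$. By (2), one pair has both radii $\sqrt{1-u}$ and centres at distance $1/\sqrt t$. The other two pairs have radii $\sqrt{1-u}$ and $\sqrt{t-u}$ and centres at distance $\sqrt t$.

Let $\Lambda(u)$ be the total area of the three lenses. They are empty for $u>1-\frac1{4t}$, and $\Lambda(t)=0$. By (12) and the first computation in Lemma 5.1, $-\Lambda'(u)=2\pi-k_t(u)$. Hence $E(t)=\pi x^2-\Lambda(\frac12)$.

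Put $\beta=\arctan x$. At $u=\frac12$, the first lens has half-angle $\beta$ at each centre, so its area is $\beta-x/(1+x^2)$. In the other two pairs the circles are orthogonal, with radii $1/\sqrt2$ and $x/\sqrt2$. Each of those lenses has area $\frac12\left(\beta+x^2(\frac\pi2-\beta)-x\right)$. Thus
$$E(t)=\tfrac\pi2x^2+g(x),\qquad g(x)=x+\frac x{1+x^2}-(2-x^2)\arctan x .$$
We have $g(0)=0$ and
$$g'(x)=2x\arctan x+\frac{2x^4}{(1+x^2)^2}.$$
Now $\arctan x\ge x-x^3/(3+x^2)$, because the difference vanishes at $0$ and has derivative $4x^4/\bigl((1+x^2)(3+x^2)^2\bigr)$. Also $(1+x^2)^2\le3+x^2$ for $x\le1$. So $g'(x)\ge2x^2$, and $g(x)\ge\frac23x^3$. ∎

**Lemma 6.5.** *If $s=\frac12$ or $s=t-\frac14t^2$, then $\phi(t,s)\le\frac{25}4+E(t)$.*

*Proof.* In the first case,
$$\phi(t,\tfrac12)=\tfrac{25}4+\tfrac54x^2+\frac{x^4}{1+x^2}\le\tfrac{25}4+\tfrac54x^2+\tfrac12x^3,$$
and Lemma 6.4 applies.

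In the second case,
$$\phi(t,s)=4+4t+\frac{t^2}2-\frac{t^3}4+\frac{t^2}{4(4-t)}\le4+4t+\frac{7t^2}{12}-\frac{t^3}4\le\frac{31}8+\frac{9t}2 .$$
The last inequality says that $6t^3-14t^2+12t-3\ge0$. This cubic is increasing and equals $\frac14$ at $t=\frac12$. So $\phi(t,s)\le\frac{49}8+\frac94x^2$.

Put $a=\frac94-\frac\pi2<0.68$. The maximum of $ax^2-\frac23x^3$ over $x\ge0$ is $a^3/3<\frac18$. Hence
$$\tfrac{49}8+\tfrac94x^2\le\tfrac{25}4+\tfrac\pi2x^2+\tfrac23x^3,$$
and Lemma 6.4 applies again. ∎

### 6.3. Proof of Proposition 6.1

Integrate Lemma 6.2 over $(\frac12,u_1)$ and Lemma 6.3 over $(u_1,1)$. This gives
$$A-f(\tfrac12)\ge\pi+E(t_2)+\int_{u_1}^1k_{t_3}(u)\,du .$$
Suppose $t_3>u_1$. The function $k_{t_3}$ is nondecreasing on $[\frac12,t_3)$, and by Lemma 6.4 its average there is at least $\pi$. So its average over $[u_1,t_3)$ is also at least $\pi$. In all cases, therefore, the last integral is at least $\pi\max(s_3-u_1,0)$.

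On the other hand, (3) and Lemma 6.5 give
$$\Phi\le\phi(t_2,u_1)+3\max(s_3-u_1,0)\le\tfrac{25}4+E(t_2)+3\max(s_3-u_1,0).$$
Since $\pi>3$, we conclude that $A-f(\frac12)\ge\pi+\Phi-\frac{25}4$. ∎

## 7. Proofs of the main theorems

*Proof of Theorem C.* Suppose $V\ge20$, and let $r,r'$ be exceptional with $\Delta=\Delta(r,r')\ge4$. By (1) and the 6-theorem, $A\le9$. So Proposition 6.1 applies. With $\delta=\pi-f(\frac12)$, it gives
$$A\ge\Phi+\left(2\pi-\tfrac{25}4\right)-\delta>\Phi+0.0331-\delta .$$
We have $\delta\le\pi$. If $\delta>0$, Proposition 5.2 with $u=\frac12$ gives $V\le9+\pi+\pi\log\frac\pi{2\delta}$. So in all cases
$$\delta\le\tfrac\pi2\,e^{\,1-(V-9)/\pi}.$$
By (1) and Proposition 4.1,
$$\Delta\,A\le\left(2\sqrt\Phi+10/V\right)^2 .$$

For $V\ge20$ we have $\delta<0.13$, so $A>\Phi-0.1$. Since $\sqrt\Phi\ge\frac52$,
$$\Delta\,A\le\left(2.2\sqrt\Phi\right)^2=4.84\,\Phi<5(\Phi-0.1)<5A .$$
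Thus $\Delta\le4$. Two slopes with the same image in the projective line over $\mathbb F_5$ have distance divisible by $5$. That line has six points, so $e(M)\le6$. This proves part 1.

For $V\ge1000$ we have $\delta<10^{-4}$, so $A>\Phi+0.033$. Since $\sqrt\Phi\le3$,
$$\Delta\,A\le4\left(\sqrt\Phi+0.005\right)^2\le4(\Phi+0.0301)<4A .$$
This contradicts $\Delta\ge4$, and proves part 2. ∎

For bounded volume we use a limiting argument, as in [Ag2, §4].

**Lemma 7.1.** *Let $M_1,M_2,\dots$ be distinct one-cusped hyperbolic manifolds of bounded volume. After passing to a subsequence, there is a hyperbolic manifold $N$ with at least two cusps, and a cusp $T_0$ of $N$, with the following properties. Each $M_i$ is obtained by filling all the other cusps of $N$, and every exceptional slope of $M_i$ is an exceptional slope of $N$ on $T_0$.*

*Proof.* By the Jørgensen–Thurston theorem [Th, §5.12], we may assume that the $M_i$ are fillings of a fixed $N$ that leave $T_0$ unfilled, and that the filling slopes tend to infinity on each other cusp.

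By the hyperbolic Dehn surgery theorem [Th, Theorem 5.8.2], there is a finite set $R$ of slopes on $T_0$ containing all exceptional slopes of $M_i$ for all large $i$. If $r\in R$ and $N(r)$ is hyperbolic, the same theorem applied to $N(r)$ shows that $M_i(r)$ is hyperbolic for large $i$. Discard finitely many terms. ∎

*Proof of Theorem B.* Suppose infinitely many distinct $M_i$ have an exceptional pair with $\Delta\ge4$ that does not arise as stated. By Theorem C their volumes are less than $1000$. By Lemma 7.1, along a subsequence these pairs are exceptional for a manifold $N$ with at least two cusps, of which the $M_i$ are fillings. By the Gordon–Wu theorem, $N$ is one of the $W_j$ and the pair is its distinguished pair. This is a contradiction. ∎

*Proof of Theorem A.* Suppose infinitely many distinct $M_i$ have $e(M_i)\ge7$. By Theorem C their volumes are less than $20$. Lemma 7.1 gives a manifold $N$ with at least two cusps and at least seven exceptional slopes on one cusp. Two of these slopes have the same image in the projective line over $\mathbb F_5$, so their distance is at least $5$. By the Gordon–Wu theorem, $N$ is the $(-2,3,8)$-pretzel link complement. But that manifold has exactly six exceptional slopes on each cusp [MP, Theorem 1.2 and Table A.1], a contradiction. ∎
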